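\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setlist{nosep}
\setlist[enumerate,1]{label=(\arabic*)}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}

\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\FF}{\mathcal F}
\newcommand{\II}{\mathcal I}
\newcommand{\EE}{\mathbb E}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}
\title{Imperfection and colourability\\ of translates of a planar convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every intersection graph of translates of a planar convex body
satisfies $\chi \leq (\rho + o(1))\,\omega$ as the clique number $\omega$ grows,
where $\rho$ is the imperfection ratio of the graph.
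Consequently, for every body, the optimal $\chi$-binding function is asymptotically linear
and its slope equals the corresponding constant for fractional colouring.
We show that this slope is at most $9/4$ for every body,
which improves the constant $3$ of Kim, Kostochka and Nakprasit.
For unit disk graphs the slope is less than $2.144$.
This improves the constant $3$ of Peeters
and also the constant $2.155$ of Gerke and McDiarmid for fractional colouring.
The main tools are a structural lemma on large induced matchings in the complement,
K\H{o}nig's Theorem and Kahn's theorem on fractional covers.
\end{abstract}

\section{Introduction}
\label{sIntro}
The colouring of unit disk graphs has long been studied as a model of frequency assignment
(see, for instance, Clark, Colbourn and Johnson~\cite{CCJ}).
In 1991, Peeters~\cite{P} showed that these graphs satisfy $\chi \leq 3\omega - 2$.
Kim, Kostochka and Nakprasit~\cite{KKN} proved the same inequality
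for the intersection graphs of translates of an arbitrary convex body in the plane.
Both bounds are obtained through degeneracy,
which can be as large as $3\omega - 3$ (see~\cite{KKN}).
In the other direction, Malesi\'nska, Piskorz and Wei{\ss}enfels~\cite{MPW}
found unit disk graphs with $\chi \geq (3\omega - 1)/2$.

It is a long-standing question whether the constant $3$ can be lowered.
For disks, it is recorded as open by Esperet, Julliot and de Mesmay~\cite{EJM}
and, in November 2026, by da Fonseca and Dutta~\cite{FD}.
Better constants are known in special cases.
Bruhn~\cite{Bruhn} showed that $\chi \leq 3\omega/2$
for unit disk graphs of independence number at most~$2$,
and Perepelitsa~\cite{Per} showed that $\chi \leq 2\omega - 1$ for translates of a square.
Results on homothets and on higher dimensions can be found
in the paper of Dumitrescu and Jiang~\cite{DJ}.

More is known about the fractional chromatic number $\chi_f$.
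Gerke and McDiarmid~\cite{GM} introduced the imperfection ratio,
which is the largest value of $\chi_f/\omega$ over all weightings of a graph,
and they showed that it is at most $1 + 2/\sqrt{3} \approx 2.155$ for unit disk graphs.
The known rounding loses too much to turn this into a bound on $\chi/\omega$ below $3$.
Da Fonseca and Dutta~\cite{FD} obtain $\chi \leq 2.0483\,\chi_f + O(1)$
for disks and for convex polygons.

We show that, when the number of colours is compared with $\omega$,
there is asymptotically no loss in passing from fractional colourings to ordinary ones
(see Theorem~\ref{mainTransfer}).
This holds uniformly for all planar convex bodies.
We also prove new bounds for the fractional problem.
Together, these results answer the question above affirmatively for every body
(see Theorem~\ref{mainBounds}).

Section~\ref{sPre} fixes the notation.
The results are stated in Section~\ref{sMain} and discussed in Section~\ref{sComm}.
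Section~\ref{sStruct} contains three lemmas on cliques and on matchings in the complement.
Section~\ref{sFrac} gives the fractional bounds.
In Section~\ref{sSample}, we construct a random induced subgraph
whose clique number is proportional to its size.
It is used in Section~\ref{sDivide} for partitioning a graph
and in Section~\ref{sRound} for rounding a fractional colouring.
The main results are deduced in Section~\ref{sProving}.

\section{Notation}
\label{sPre}
We write $\omega(G)$, $\chi(G)$ and $\chi_f(G)$ for the clique number,
the chromatic number and the fractional chromatic number of a graph $G$,
and $\omega(X)$ for $\omega(G[X])$.
If some random independent set contains each vertex with probability at least $1/t$,
then $\chi_f(G) \leq t$.
We let
\[
\rho(G) = \max \{ \chi_f(H)/\omega(H) : H \text{ is a non-empty induced subgraph of } G \}.
\]
The imperfection ratio is defined similarly, but it also allows replacing vertices by cliques,
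and so it is at least $\rho(G)$.

A set of vertices is \emph{cobipartite} if it is the union of two cliques.
A \emph{co-matching} is a set $M$ of disjoint pairs of non-adjacent vertices,
and $V(M)$ is the union of these pairs.
It is \emph{induced} if every two vertices from distinct pairs are adjacent.
By K\H{o}nig's Theorem, a maximum co-matching $M$ in a cobipartite set $L$ satisfies
\begin{equation}\label{eKonig}
\omega(L) = |L| - |M|.
\end{equation}

A \emph{convex body} is a compact convex subset of the plane with non-empty interior.
A \emph{$C$-graph} is the intersection graph of a finite family of translates
of a convex body $C$ (repetitions are allowed),
and a \emph{translate graph} is a $C$-graph for some $C$.
We let $f_C(w)$ be the largest chromatic number of a $C$-graph with clique number at most $w$,
and $\rho(C)$ be the supremum of $\chi_f(G)/\omega(G)$ over all $C$-graphs $G$.
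Since repetitions are allowed, $\rho(C)$ is also the supremum of their imperfection ratios.

We let $\norm{\cdot}$ be the norm with unit ball $B = C - C$,
and we identify each vertex with its translation vector
(distinct vertices may have the same position).
Distinct vertices $v$ and $v'$ are adjacent if and only if $\norm{v - v'} \leq 1$.
Such a representation is \emph{normal} if $B$ is smooth and strictly convex and
\[
\norm{z}_\infty \leq \norm{z} \leq 2\norm{z}_\infty \quad \text{for every } z.
\]
Every translate graph has a normal representation.
Indeed, a finite graph does not change when $B$ is replaced
by a slightly larger smooth and strictly convex symmetric body,
and the inequalities hold in the coordinates given by an Auerbach basis.
Except in Section~\ref{sFrac}, all proofs use normal representations.
In particular, the vertices in an axis-parallel square of side $1/2$ form a clique,
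and every clique lies in an axis-parallel square of side $1$.

\section{Main results}
\label{sMain}
The first result reduces the colouring of translate graphs to fractional colouring.

\begin{theorem}\label{mainTransfer}
For every $\eps > 0$, there exists $w_0$ such that
every translate graph $G$ with $\omega(G) \geq w_0$ satisfies
$\chi(G) \leq (\rho(G) + \eps)\,\omega(G)$.
\end{theorem}

The second result concerns the optimal binding functions.

\begin{theorem}\label{mainBounds}
The following statements hold for every convex body $C$.
\begin{enumerate}
\item The limit $\lim_{w \to \infty} f_C(w)/w$ exists and equals $\rho(C)$.
\item We have $\rho(C) \leq 9/4$. Moreover, $f_C(w) \leq (9/4 + o(1))\,w$ uniformly in $C$.
\item If $C$ is a disk, then $\rho(C) < 2.144$.
In particular, every unit disk graph with sufficiently large clique number
satisfies $\chi \leq 2.144\,\omega$.
\end{enumerate}
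\end{theorem}

The proof of Theorem~\ref{mainTransfer} uses the following partition theorem,
in which the constant $1/k$ is clearly optimal.

\begin{theorem}\label{mainDivide}
For every positive integer $k$ and every $\eps > 0$, there exists $w_0$ such that
the vertices of every translate graph $G$ with $\omega(G) \geq w_0$
can be partitioned into $k$ sets, each of clique number at most $(1/k + \eps)\,\omega(G)$.
\end{theorem}

\section{Commentary on the main results}
\label{sComm}
For small clique numbers we can use the bound $3\omega - 2$ of~\cite{KKN}.
Together with Theorem~\ref{mainBounds}, it gives an absolute constant $c < 3$
such that all translate graphs satisfy $\chi \leq c\,\omega$.
Our thresholds $w_0$ are very large and we do not estimate them.
We do not determine $\rho(C)$, even for the disk.
Also, Theorem~\ref{mainTransfer} does not assert that $\chi(G)$ is close to $\chi_f(G)$,
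since the maximum defining $\rho(G)$ may be attained by a proper subgraph.

Theorem~\ref{mainTransfer} fails for general graphs.
There are triangle-free Kneser graphs with $\chi_f < 3$ and arbitrarily large chromatic number,
and the join of many copies of such a graph has $\rho < 3/2$
while both $\omega$ and $\chi/\omega$ are large.

A uniformly random partition does not prove Theorem~\ref{mainDivide}.
Consider $2t$ equally spaced points on a circle of diameter slightly greater than $1$.
The antipodal pairs form an induced co-matching in the unit disk graph, so $\omega = t$,
but a random half of the points contains a clique of size about $3t/4$.
In this example, the remedy is to keep each pair together.
In general, a vertex may lie in many large induced co-matchings
and have a different partner in each.
The main geometric point is that, for most vertices,
all these partners lie in almost the same direction.
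This allows us to group the vertices into bounded cobipartite sets
which keep almost all the pairs together (see Lemma~\ref{lBins}).

\section{Structure of cliques and co-matchings}
\label{sStruct}
For vertices $a$ and $b$ which are adjacent or equal, their \emph{lens} is the set
of all vertices at distance at most $\norm{a - b}$ from both $a$ and $b$.
Item (1) of the next lemma is due to Clark et al.~\cite{CCJ} for disks
and to Bonnet, Grelier and Miltzow~\cite{BGM} in general. We include its short proof.

\begin{lemma}\label{lLens}
The following statements hold.
\begin{enumerate}
\item In a translate graph, every non-empty clique lies in a lens, and every lens is cobipartite.
\item For every $\eta > 0$, there exists $s(\eta)$ such that every translate graph on $n$ vertices
has a family of at most $s(\eta)$ lenses with the following property.
For every lens $L'$, some member $L$ of the family satisfies $|L' \sm L| \leq \eta n$.
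\end{enumerate}
\end{lemma}

\begin{proof}
A clique lies in the lens of a farthest pair of its vertices.
Let $v$ and $v'$ belong to the lens of $a$ and $b$, and let $r = \norm{a - b} \leq 1$.
We can assume that $r > 0$.
It suffices to show that $\norm{v - v'} \leq r$
when $v$ and $v'$ lie in the same closed half-plane bounded by the line $ab$.
If one of them lies in the convex hull of $a$, $b$ and the other,
then this follows from the convexity of the norm.
(This includes the case that one of them is on the line, since it is then on the segment $ab$.)
Otherwise, we can assume that the segments $av$ and $bv'$ cross.
The triangle inequality at the crossing point gives
$\norm{v - v'} + \norm{a - b} \leq \norm{a - v} + \norm{b - v'} \leq 2r$.

For (2), we use two known results.
Nasz\'odi and Taschuk~\cite{NT} showed that the positive homothets of a planar convex body
form a family of VC-dimension at most $3$.
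By the packing bound of Haussler~\cite{H}, a family of subsets of an $n$-element set
with VC-dimension at most $3$ has a subfamily, of size bounded in terms of $\eta$,
such that every member differs from a member of the subfamily in at most $\eta n/4$ elements.
We apply this to the sets of vertices cut out by balls.
Every lens is the intersection of two such sets,
and we classify the lenses by the two approximating members.
Lenses in the same class differ in at most $\eta n$ vertices,
so it suffices to take one lens from each class.
\end{proof}

We say that a partition \emph{splits} a pair if its two vertices lie in different parts.
The following is the main structural lemma.

\begin{lemma}\label{lBins}
For every positive integer $T$ and every $\eta \in (0,1]$,
there exist $m$ and $n_0$ with the following property.
Let $G$ be a translate graph on $n \geq n_0$ vertices
and $\FF$ be a family of at most $T$ induced co-matchings of $G$.
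Then $V(G)$ has a partition into cobipartite sets of size at most $m$
which splits at most $\eta n$ of the pairs belonging to members of $\FF$.
\end{lemma}

\begin{proof}
We let $\tau = \eta/(24T)$ and $m = \lceil 16T^3/\eta \rceil$,
and let $S$ be the boundary of $B$.
For $u \in S$, let $\phi_u$ be the linear functional with $\phi_u(u) = 1 = \max_B \phi_u$.
Since $B$ is smooth and strictly convex, the map sending $u$ to the direction of $\phi_u$
is a homeomorphism from $S$ onto the circle of directions.

For $F \in \FF$ and a pair $\{v, v'\}$ of $F$, we let $u_F(v) = (v - v')/\norm{v - v'}$.
As $F$ is induced, every vertex of $V(F) \sm \{v\}$ lies in $v' + B$.
Hence, for $u = u_F(v)$, we get
\begin{equation}\label{eExposed}
\phi_u(z) \leq \phi_u(v') + 1 < \phi_u(v) \quad \text{for every } z \in V(F) \sm \{v\}.
\end{equation}
A vertex $v$ is \emph{covered} if it lies in $V(F)$ for some $F \in \FF$.
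For each covered vertex $v$, we fix one such member and call it $F(v)$.
We let $u(v) = u_{F(v)}(v)$, and let $c(v)$ be the midpoint of the pair of $F(v)$ containing $v$.

By~\eqref{eExposed}, each point of $S$ equals $u(v)$ for at most $T$ vertices $v$.
We choose a centrally symmetric set of $N$ \emph{cut points} on $S$,
which divide $S$ into half-open \emph{arcs}, all oriented in the same way, so that
\begin{itemize}
\item every arc has diameter at most $\tau$, and
\item for every arc $A$, at most $m$ vertices $v$ satisfy $u(v) \in A \cup -A$.
\end{itemize}
This is possible with $N \leq 4n/m + 16/\tau + 4$.
Indeed, identify antipodal points of $S$ and cut greedily to meet the second condition.
Since $2T \leq m/2$, every interval except the last receives at least $m/2$ vertices.
Then add cut points to meet the first condition,
using that $S$ has length at most $16$ (as $B \subseteq [-1,1]^2$).

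A pair of a member of $\FF$ is \emph{long} if its vertices are at distance greater than $1 + \tau$.
A covered vertex $v$ is \emph{bad} if it lies in a long pair,
or if $u_F(v)$ and $u(v)$ lie in different arcs for some $F \in \FF$ with $v \in V(F)$.
The remaining covered vertices are \emph{good}.

\begin{claim}\label{cBad}
There are at most $T^2 N + 2T(1 + 2/\tau)^2$ bad vertices.
\end{claim}
\begin{proof}[Proof of Claim~\ref{cBad}]
If $\{v, v'\}$ and $\{z, z'\}$ are distinct long pairs of the same member of $\FF$, then
$1 \geq \norm{v - z} \geq \norm{v - v'} - \norm{z - v'} > \tau$.
Comparing areas, we see that each member has at most $(1 + 2/\tau)^2$ long pairs.

Next, fix $F, F' \in \FF$ and let $P = V(F) \cap V(F')$.
For $v \in P$, let $J_v$ be the set of all $u \in S$
such that $\phi_u(z) < \phi_u(v)$ for every $z \in P \sm \{v\}$.
The sets $J_v$ are pairwise disjoint.
Each of them is connected, since the functionals satisfying these inequalities form a convex cone.
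By~\eqref{eExposed}, the set $J_v$ contains both $u_F(v)$ and $u_{F'}(v)$.
If these two points lie in different arcs, then $J_v$ contains a cut point,
and so this happens for at most $N$ vertices of $P$.
The claim follows by summing over $F$ and $F'$.
\end{proof}

We place a uniformly shifted axis-parallel grid whose cells have side $1/4$.
For each arc $A$ and each cell, we form a part consisting of all good vertices $v$
with $u(v) \in A \cup -A$ and with $c(v)$ in the cell.
Every other vertex forms a part by itself. All parts have size at most $m$.

A good vertex $v$ satisfies $v = c(v) + \frac{\ell}{2} u(v)$ for some $\ell \in (1, 1 + \tau]$, and thus
\begin{equation}\label{eMid}
\norm{v - c(v) - u/2} \leq \tau \quad \text{for every $u$ in the arc containing $u(v)$.}
\end{equation}
Hence two good vertices with the same arc and the same cell
are at distance at most $1/2 + 2\tau \leq 1$.
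It follows that every part is cobipartite.

Consider a pair $\{v, v'\}$ of some $F \in \FF$ with both vertices good,
and let $A$ be the arc containing $u = u_F(v)$.
Then $u(v) \in A$, and $u(v') \in -A$ because $u_F(v') = -u$.
By~\eqref{eMid},
\[
\norm{c(v) - c(v')} \leq 2\tau + \norm{v - v' - u} \leq 3\tau,
\]
and so the pair is split with probability at most $24\tau$.
There are at most $Tn/2$ pairs,
so for some position of the grid at most $\eta n/2$ pairs of good vertices are split.
Every vertex lies in at most $T$ pairs.
By Claim~\ref{cBad}, the number of pairs containing a bad vertex is at most
$4T^3 n/m + O_{T,\eta}(1)$, which is at most $\eta n/2$ for large $n$.
\end{proof}

The last lemma deals with co-matchings which contain no large induced co-matching.
Its proof is the container argument of Kleitman and Winston~\cite{KW}.

\begin{lemma}\label{lContainers}
Let $d$ be a positive integer and $M$ be a co-matching in a graph on $n$ vertices.
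Suppose that every induced co-matching contained in $M$ has at most $t$ pairs.
Then there is a family of at most $(ed)^{n/d}$ sets, each of size at most $|M| + 2dt$,
such that every clique in $V(M)$ is contained in one of them.
\end{lemma}

\begin{proof}
A vertex is not counted as its own non-neighbour.
For $X \subseteq V(M)$, let $U(X)$ consist of the vertices of $V(M)$ with no non-neighbour in $X$,
and let $W(X)$ consist of the vertices of $U(X)$ with fewer than $d$ non-neighbours in $U(X)$.
We take the sets $W(X)$ with $|X| \leq n/d$. There are at most $(ed)^{n/d}$ of them.

Given a clique $K$ in $V(M)$, start with $X = \emptyset$.
While some vertex of $K$ has at least $d$ non-neighbours in $U(X)$, add it to $X$.
Each step removes at least $d$ vertices from $U(X)$ and keeps $K \subseteq U(X)$.
Hence the process ends with $|X| \leq n/d$ and $K \subseteq W(X)$.

Each pair of $M$ contained in $W(X)$ is joined by a non-edge to fewer than $2d$ other such pairs.
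A greedy choice yields an induced co-matching containing at least a $1/(2d)$ fraction of these pairs.
So there are at most $2dt$ of them, and $|W(X)| \leq |M| + 2dt$.
\end{proof}

\section{Showing the fractional bounds}
\label{sFrac}
In this section, we prove the following.

\begin{prop}\label{pFrac}
Every translate graph satisfies $\chi_f \leq \frac{9}{4}\,\omega$,
and every unit disk graph satisfies $\chi_f \leq 2.1439\,\omega$.
\end{prop}

Like Gerke and McDiarmid~\cite{GM}, we use randomly placed strips which induce perfect graphs.
For a general body, we have to find a good direction for the strips.
For the disk, we move the strips closer together and remove the resulting conflicts.
The Euclidean case of the first lemma is known
(see Gr\"af, Stumpf and Wei{\ss}enfels~\cite{GSW}).

\begin{lemma}\label{lStrip}
Let $a, b, c$ be vectors of norm $1$ with $a + b + c = 0$,
and choose linear coordinates so that $a = (1,0)$ and $b = (-1/2, 1)$.
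Then the vertices in any horizontal strip of height $1$ induce a perfect graph.
\end{lemma}

\begin{proof}
For $|t| \leq 1$, let $r(t) = \max\{x : (x,t) \in B\}$.
The function $r$ is concave and $r(0) = 1$.
Since $B$ contains the four points $(\pm 1/2, \pm 1)$, we have $r(t) \geq 1 - |t|/2$,
and hence $r(t) \leq 2r(0) - r(-t) \leq 1 + |t|/2$.

We show that $r(s + t) \leq r(s) + r(t)$ whenever $s$, $t$ and $s + t$ lie in $[-1,1]$.
If $s$ and $t$ have the same sign, then this follows from concavity and $r(0) \geq 0$.
Otherwise, we can assume that $s \geq -t \geq 0$,
by exchanging $s$ and $t$ and reflecting $r$ if necessary.
Then concavity gives
\[
r(s + t) - r(s) \leq r(1 + t) - r(1) \leq 1 + \frac{1 + t}{2} - \frac{1}{2}
= 1 - \frac{|t|}{2} \leq r(t).
\]
For vertices $v, v'$ in the strip, write $v \prec v'$ if $v' - v = (x,t)$ with $x > r(t)$.
The inequality above shows that $\prec$ is a strict partial order.
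By the symmetry of $B$, two distinct vertices are comparable if and only if they are non-adjacent.
The lemma follows from Dilworth's Theorem.
\end{proof}

\begin{lemma}\label{lHexagon}
For every norm on the plane, the vectors in Lemma~\ref{lStrip} can be chosen so that
every point $(x,y)$ of $B$ satisfies $|y| < 5/4$.
\end{lemma}

\begin{proof}
We choose $a, b, c \in B$ with $a + b + c = 0$ so that
$\det(a,b) = \det(b,c) = \det(c,a)$ is maximum, and we scale the determinant so that this value is $1$.
All three vectors have norm~$1$.
Indeed, if $a$ were an interior point of $B$, then $b$ would be a local, and hence global,
maximum of $\det(\cdot, c)$ on $B$.
This functional takes the same value at the interior point $b + c = -a$, which is impossible.

In the coordinates of Lemma~\ref{lStrip}, the second coordinate is $\det(a, \cdot)$.
As the three vectors can be permuted cyclically, we may suppose for a contradiction that
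each of $\det(a, \cdot)$, $\det(b, \cdot)$ and $\det(c, \cdot)$ takes the value $5/4$ on $B$.

For $u \in \{a,b,c\}$, choose a linear functional $\phi_u$ with $\phi_u(u) = 1 = \max_B \phi_u$.
For distinct $u, v \in \{a,b,c\}$, let $\kappa_{uv} = -\phi_u(v)$.
These six numbers are at most $1$, and two of them with the same first index add up to $1$.
In particular, they are non-negative.

Take $z = \mu b - \nu c \in B$ with $\det(a,z) = \mu + \nu = 5/4$.
We have $\phi_b(z) = 5/4 - \nu\kappa_{ba}$ and $-\phi_c(z) = 5/4 - \mu\kappa_{ca}$,
and both values are at most $1$. Thus
\begin{equation}\label{eKappa}
\nu\kappa_{ba} \geq 1/4 \quad\text{and}\quad \mu\kappa_{ca} \geq 1/4,
\end{equation}
which gives $1/\kappa_{ba} + 1/\kappa_{ca} \leq 5$.
The same holds after permuting $a,b,c$ cyclically.
Let $\kappa$ be the least of the six numbers.
All of them are at most $1 - \kappa$, so $1/\kappa + 1/(1 - \kappa) \leq 5$, and hence $\kappa > 3/11$.
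Therefore all six numbers are less than $8/11$.
By~\eqref{eKappa}, both $\mu$ and $\nu$ are greater than $11/32$, and so both are less than $29/32$.

If $\mu \geq \nu$, then the segment from $z$ to $-c$ contains the point $\lambda(b - c)$ with
\[
\lambda = \frac{\mu}{1 + \mu - \nu} = \frac{\mu}{2\mu - 1/4} > \frac{29}{50}.
\]
If $\nu > \mu$, then the same computation applies to the segment from $z$ to $b$.
Hence $B$ contains $\frac{29}{50}(b - c)$,
and likewise $\frac{29}{50}(c - a)$ and $\frac{29}{50}(a - b)$.
These three vectors add up to zero, and the determinant of the first two is $3(29/50)^2 > 1$.
This contradicts the choice of $a,b,c$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pFrac}]
In the coordinates given by Lemma~\ref{lHexagon}, take horizontal strips of height $1$
separated by gaps of height $5/4$, with a uniformly random offset.
No edge joins two distinct strips,
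so the vertices in the strips can be coloured with $\omega$ colours by Lemma~\ref{lStrip}.
The class of a uniformly random colour contains each vertex with probability $4/(9\omega)$.
This proves the first bound.

For the Euclidean norm, Lemma~\ref{lStrip} applies to strips of width $h = \sqrt{3}/2$ in any direction.
Let $\theta = 1/4$ and $g = \cos\theta$.
We choose a uniformly random unit vector as the upward direction,
and take horizontal strips of width $h$ separated by gaps of width $g$, with a uniformly random offset.
We colour each strip with $\omega$ colours and, independently for each strip,
select the class of a uniformly random colour.
Then we discard every selected vertex which has a selected neighbour in a higher strip.
The remaining vertices form an independent set.

A vertex $v$ is selected with probability $h/((h + g)\omega)$.
Let $v'$ be a neighbour of $v$.
If the upward component of $v' - v$ is $t$, then the probability over the offset that
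$v$ lies in a strip and $v'$ lies in a higher strip is $\max\{0, t - g\}/(h + g)$.
Here $t = \norm{v' - v}\cos\psi$ for a uniformly random angle $\psi$.
So the probability that $v$ and $v'$ are both selected, with $v'$ in a higher strip, is at most
\[
\frac{1}{(h + g)\omega^2} \cdot \frac{1}{2\pi}\int_{-\theta}^{\theta} (\cos\psi - g)\,d\psi
= \frac{\sin\theta - \theta\cos\theta}{\pi (h + g)\omega^2}
\leq \frac{\theta^3}{3\pi (h + g)\omega^2}.
\]
The unit disk centred at $v$ is the union of six sectors of diameter $1$,
so $v$ has fewer than $6\omega$ neighbours.
Hence $v$ remains with probability at least $(h - 2\theta^3/\pi)/((h + g)\omega)$, and
\[
\frac{\chi_f}{\omega} \leq \frac{h + g}{h - 1/(32\pi)}
< \frac{0.8661 + 0.969}{0.866 - 0.01} < 2.1439. \qedhere
\]
\end{proof}

\section{Sampling with proportional clique number}
\label{sSample}
We now combine the lemmas of Section~\ref{sStruct}.
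In Section~\ref{sRound}, the sampling probability has to be small
compared with the size of the parts, and the function $g$ below allows for this.

\begin{prop}\label{pSample}
For every positive integer $r$, every $\eps \in (0,1)$ and every function
$g \colon \mathbb{N} \to (0,1]$, there exists $n_0$ with the following property.
Let $G$ be a translate graph on $n \geq n_0$ vertices, and let $Y_1, \dots, Y_r \subseteq V(G)$.
Then there are an integer $m$ and a partition of $V(G)$
into cobipartite sets of size at most $m$, called \emph{bins}, as follows.
If each bin is taken independently with probability $p = g(m)$
and $R$ is the union of the bins taken, then with probability at least $1 - \eps p$,
\[
\omega(Y \cap R) \leq p\,(\omega(Y) + \eps n) \quad \text{for every } Y \in \{Y_1, \dots, Y_r\}.
\]
\end{prop}

\begin{proof}
We first choose constants which do not depend on $G$.
Let $\eta = \eps/7$ and $s = r \cdot s(\eta)$, where $s(\eta)$ is given by Lemma~\ref{lLens}.
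Let $\delta_0 = 1$.
Given $\delta_j$, let $m_j$ be the integer given by Lemma~\ref{lBins}
for $T = \lceil s/\delta_j \rceil$ and $\eta$, and let $c_j = \eta^2 g(m_j)^2/m_j$.
Choose a positive integer $d_j$ with $\ln(e d_j)/d_j \leq c_j$,
and let $\delta_{j+1} = \min\{\delta_j/2,\ \eta/(2d_j)\}$.
We only use the indices $j < \lceil s/\eta \rceil$,
so we can assume that $n$ is large with respect to all these constants.

Applying Lemma~\ref{lLens} to each of $G[Y_1], \dots, G[Y_r]$,
we obtain at most $s$ cobipartite sets $L_1, L_2, \dots$ with the following property.
For each $Y \in \{Y_1, \dots, Y_r\}$, each lens $L'$ of $G[Y]$ can be assigned a set $L_i \subseteq Y$
with $|L' \sm L_i| \leq \eta n$.
Let $M_i$ be a maximum co-matching in $L_i$.
We decompose $M_i$ into \emph{layers}
by repeatedly removing a largest induced co-matching contained in what is left of $M_i$.

The layers of all $M_i$ contain at most $sn/2$ pairs in total.
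Hence there is $j < \lceil s/\eta \rceil$ such that
the layers of size in $[\delta_{j+1} n, \delta_j n)$ contain at most $\eta n$ pairs in total.
We call these layers \emph{medium}, the layers of size at least $\delta_j n$ \emph{large},
and the remaining layers \emph{small}.
There are at most $s/\delta_j$ large layers.
We apply Lemma~\ref{lBins} to them and take the resulting parts as the bins.
We write $m = m_j$, $p = g(m)$ and $c = c_j$.

Let $M_i'$ be the union of the small layers of $M_i$.
We define three kinds of \emph{test sets}.
\begin{itemize}
\item
For each lens $L'$ as above and its assigned set $L_i$, the set $L' \sm L_i$ is a test set.
It has size at most $\eta n$.
\item
By the choice of the layers, every induced co-matching contained in $M_i'$
has fewer than $\delta_{j+1} n$ pairs.
The sets given by Lemma~\ref{lContainers} for $M_i'$ and $d_j$ are test sets.
For each $i$, there are at most $e^{cn}$ of them, and each has size at most $|M_i'| + \eta n$.
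\item
For each $i$, we obtain a test set $A_i$ from $L_i \sm V(M_i')$
by deleting one vertex from each unsplit pair in a large layer of $M_i$.
At least $|M_i| - |M_i'| - 2\eta n$ vertices are deleted.
By~\eqref{eKonig}, we get $|A_i| \leq \omega(L_i) - |M_i'| + 2\eta n$.
\end{itemize}

For a fixed set $A$, the number $|A \cap R|$ is a sum of independent variables, one for each bin,
and the squares of their ranges add up to at most $mn$.
By Hoeffding's inequality, the bound
\begin{equation}\label{eTest}
|A \cap R| \leq p\,(|A| + \eta n)
\end{equation}
fails with probability at most $e^{-2cn}$.
There are at most $rn^2 + se^{cn} + s$ test sets.
Since $n$ is large, all of them satisfy~\eqref{eTest} with probability at least $1 - \eps p$.
Assume that they do.

Let $K$ be a non-empty clique in $Y \cap R$.
Let $L'$ be a lens of $G[Y]$ containing $K$, and let $L_i$ be the set assigned to it.
The clique $K \cap V(M_i')$ lies in a test set $W$ of the second kind.
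From each unsplit pair, $K$ contains at most one vertex,
and if it contains one, then both vertices of the pair lie in $R$.
Hence $K$ has at most $|A_i \cap R|$ vertices in $L_i \sm V(M_i')$.
We conclude that
\[
|K| \leq |(L' \sm L_i) \cap R| + |W \cap R| + |A_i \cap R|
\leq p\,(\omega(L_i) + 7\eta n) \leq p\,(\omega(Y) + \eps n). \qedhere
\]
\end{proof}

\section{Dividing the clique number}
\label{sDivide}
The error term in Proposition~\ref{pSample} is proportional to $n$,
so the proposition is directly useful only in bounded regions of the plane.
To combine partitions of such regions, we control the clique number locally.

Let $G$ be a translate graph with a normal representation, and let $w = \omega(G)$.
A \emph{window} is the set of vertices in a square $z + [0,2)^2$ with $z \in \mathbb{Z}^2$.
Every clique lies in a window.
A \emph{$(k,\eps)$-division} of a set $X \subseteq V(G)$ is a partition of $X$
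into possibly empty sets $X_1, \dots, X_k$ such that
\[
\omega(X_j \cap Y) \leq \omega(X \cap Y)/k + \eps w
\quad \text{for every $j$ and every window $Y$.}
\]

\begin{prop}\label{pDivide}
For every positive integer $k$ and every $\eps > 0$, there exists $w_0$ such that
$V(G)$ has a $(k,\eps)$-division whenever $w \geq w_0$.
\end{prop}

\begin{proof}
Let each of $a$ and $b$ be a positive integer or $\infty$.
We say that $(a,b)$ is \emph{divisible} if for all $k$ and $\eps \in (0,1)$ there exists $w_0$ such that,
in every $G$ with $w \geq w_0$, every set of vertices lying in an axis-parallel rectangle
of width $a$ and height $b$ has a $(k,\eps)$-division.

\begin{claim}\label{cFinite}
If $a$ and $b$ are finite, then $(a,b)$ is divisible.
\end{claim}
\begin{proof}[Proof of Claim~\ref{cFinite}]
A set $X$ in such a rectangle satisfies $|X| \leq 4abw$ and meets at most $(a + 3)(b + 3)$ windows.
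If $|X| \leq \eps w$, then any partition will do.
Otherwise $|X|$ is large.
We apply Proposition~\ref{pSample} to $G[X]$ and the intersections of $X$ with these windows,
with the constant function $g = 1/k$ and with $\eps/(4ab)$ in place of $\eps$.
We assign each bin to one of $X_1, \dots, X_k$ independently and uniformly at random.
Each $X_j$ is distributed as $R$,
so it violates the required inequalities with probability less than $1/k$.
Hence some outcome is a $(k,\eps)$-division.
\end{proof}

\begin{claim}\label{cGlue}
If $(a,b)$ is divisible for every finite $a$, then $(\infty, b)$ is divisible.
The same holds with the two coordinates exchanged.
\end{claim}
\begin{proof}[Proof of Claim~\ref{cGlue}]
Given $k$ and $\eps$, let $r = \lceil 2/\eps \rceil$ and $\eta = \eps/(2r + 6)$ and $a = 2r + 2$,
and assume that $w$ is large.
Let $X$ lie in a rectangle of height $b$, and write $x(v)$ for the first coordinate of a vertex $v$.
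For each integer $i$, let $X^i$ consist of the vertices of $X$ with $ia \leq x(v) < (i + 1)a$,
and take an $(r,\eta)$-division $X^i_1, \dots, X^i_r$ of $X^i$.
We form a new partition of $X$ into sets $P_i$.
A vertex $v \in X^i_j$ is put into $P_i$ if $x(v) < ia + 2j$, and into $P_{i+1}$ otherwise.

Consider a window $Y$ whose horizontal range is $[t, t + 2)$.
If $t + 1 = ia$ for some $i$, then $X \cap Y \subseteq P_i$.
Otherwise $X \cap Y \subseteq X^i$ for some $i$.
In that case, each set $X^i_j \cap Y$ lies entirely in $P_i$ or entirely in $P_{i+1}$,
except possibly for the one index with $ia + 2j = t + 1$.
In both cases, $Y$ meets at most two of the sets $P_i$, and
\[
\sum_i \omega(P_i \cap Y) \leq (r + 1)\left( \frac{\omega(X \cap Y)}{r} + \eta w \right)
\leq \omega(X \cap Y) + \frac{w}{r} + (r + 1)\eta w.
\]
Each $P_i$ lies in a rectangle of width $2a$ and height $b$, so it has a $(k,\eta)$-division.
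Let $X_j$ be the union of the $j$-th parts of these divisions. Then
\[
\omega(X_j \cap Y) \leq \frac{1}{k}\sum_i \omega(P_i \cap Y) + 2\eta w
\leq \frac{\omega(X \cap Y)}{k} + \frac{w}{r} + (r + 3)\eta w
\leq \frac{\omega(X \cap Y)}{k} + \eps w. \qedhere
\]
\end{proof}

By Claims~\ref{cFinite} and~\ref{cGlue}, the pair $(\infty, b)$ is divisible for every finite $b$.
Applying Claim~\ref{cGlue} in the other coordinate shows that $(\infty, \infty)$ is divisible.
\end{proof}

\section{Rounding a fractional colouring}
\label{sRound}
In this section, we colour translate graphs of bounded independence number.

\begin{prop}\label{pRound}
For every positive integer $a$ and every $\eps \in (0,1)$, there exists $n_0$ such that
every translate graph $G$ on $n \geq n_0$ vertices with independence number at most $a$ satisfies
$\chi(G) \leq \rho(G)\,\omega(G) + \eps n$.
\end{prop}

We use Kahn's fractional form of the Frankl--R\"odl--Pippenger theorem~\cite{K}
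(see also Kahn and Kayll~\cite{KK}).

\begin{theorem}[Kahn]\label{tKahn}
For every positive integer $a$ and every $\eta > 0$, there exists $\gamma > 0$ with the following property.
Let $t$ be a non-negative weighting of the edges of a hypergraph whose edges have size at most $a$.
Suppose that every vertex lies in edges of total weight at least $1$,
and every two distinct vertices lie together in edges of total weight at most $\gamma$.
Then the vertices can be covered by at most $(1 + \eta)\sum_A t(A)$ edges.
\end{theorem}

Averaging fractional colourings of random samples
makes the weight on two vertices small when they lie in different bins.
Within a bin, we round using the matching polytope.
Large pair weights are also handled through the matching polytope in~\cite{KK}.
Here the relevant graphs are bipartite and of bounded size, which permits a direct argument.

\begin{proof}[Proof of Proposition~\ref{pRound}]
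We write $\rho = \rho(G)$ and $w = \omega(G)$. By Proposition~\ref{pFrac}, we have $\rho \leq 3$.
Let $\eta = \eps/(2a + 17)$, and let $\gamma$ be given by Theorem~\ref{tKahn}.
We apply Proposition~\ref{pSample} with $r = 1$ and $Y_1 = V(G)$, with $\eta$ in place of $\eps$, and with
\[
g(m) = \frac{\min\{\gamma, \eta^2\}}{am} \left( \frac{\eta}{m} \right)^a.
\]
We obtain $m$, the bins, $p = g(m)$ and the random set $R$.
Since $\omega(R) \leq n$ always holds, we have $\EE\,\omega(R) \leq p\,(w + 2\eta n)$.
We let $\sigma = \eta/m$.

For each outcome $R$, choose non-negative weights $y_R(I)$
on the non-empty independent sets $I \subseteq R$, of total weight at most $\rho\,\omega(R)$,
so that every vertex of $R$ lies in sets of total weight exactly $1$.
(Equality can be arranged because subsets of independent sets are independent.)
We put $y_R(I) = 0$ for $I \not\subseteq R$, and let $y(I) = \EE\, y_R(I)/p$. Then
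\begin{equation}\label{eY}
\sum_{I \ni v} y(I) = 1 \text{ for every vertex } v,
\qquad \sum_I y(I) \leq \rho w + 6\eta n.
\end{equation}
Two distinct bins both lie in $R$ with probability $p^2$,
and the sets meeting a given bin have total $y_R$-weight at most $m$.
Hence, for distinct bins $\beta$ and $\beta'$,
\begin{equation}\label{eSpread}
\sum_{I \text{ meets both } \beta \text{ and } \beta'} y(I) \leq mp.
\end{equation}

A \emph{piece} is a non-empty independent subset of a bin.
Each piece has one or two vertices, and there are at most $mn$ pieces.
The \emph{pieces of} an independent set $I$ are its non-empty intersections with the bins.
Let $\pi(Q)$ be the total $y$-weight of the sets having $Q$ as a piece.
By~\eqref{eY}, we have $\sum_{Q \ni v} \pi(Q) = 1$ for every vertex $v$.

In each bin, the values of $\pi$ on the two-vertex pieces form a fractional matching
in the complement of the bin.
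This complement is bipartite, so the fractional matching is a convex combination of matchings.
Completing these matchings by singletons, we obtain a random partition of the bin into pieces
in which each piece $Q$ appears with probability $\pi(Q)$.
We take these partitions independently for all bins and call their members \emph{chosen}.

Let $\II$ be the family of non-empty independent sets all of whose pieces satisfy $\pi(Q) \geq \sigma$.
The sets outside $\II$ have total $y$-weight at most $\sigma mn = \eta n$.
If $I \in \II$ and all pieces of $I$ are chosen, then we let
\[
t(I) = y(I) \Big/ \prod_{Q \text{ a piece of } I} \pi(Q),
\]
and otherwise we let $t(I) = 0$.
Thus $\EE\, t(I) = y(I)$ for $I \in \II$, and $t(I) \leq \sigma^{-a} y(I)$ always holds.
Let $\lambda(Q)$ be the total $t$-weight of the sets having $Q$ as a piece.

\begin{claim}\label{cDeficit}
The expected value of $\sum_{Q \text{ chosen}} \max\{0, 1 - \lambda(Q)\}$ is at most $(a + 1)\eta n$.
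\end{claim}
\begin{proof}[Proof of Claim~\ref{cDeficit}]
Fix a piece $Q$ with $\pi(Q) > 0$, and condition on $Q$ being chosen.
The conditional mean $\mu(Q)$ of $\lambda(Q)$ is the total $y$-weight
of the sets of $\II$ having $Q$ as a piece, divided by $\pi(Q)$.
In particular, $\mu(Q) \leq 1$.
Since every independent set has at most $a$ pieces,
we get $\sum_Q \pi(Q)(1 - \mu(Q)) \leq a\eta n$.

If $I$ and $J$ both have $Q$ as a piece, then $t(I)$ and $t(J)$ are conditionally independent
unless $I$ and $J$ meet a common bin other than the bin of $Q$.
For fixed $I$, the sets $J$ of this kind have total $y$-weight at most $amp$ by~\eqref{eSpread}.
So their total $t$-weight is always at most $amp\,\sigma^{-a} \leq \eta^2$.
It follows that the conditional variance of $\lambda(Q)$ is at most $\mu(Q)\eta^2 \leq \eta^2$.
Hence the conditional mean of $\max\{0, 1 - \lambda(Q)\}$ is at most $1 - \mu(Q) + \eta$.
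We multiply by $\pi(Q)$ and sum over $Q$, using $\sum_Q \pi(Q) \leq n$.
\end{proof}

Consider the hypergraph whose vertices are the chosen pieces
and whose edges correspond to the non-empty independent sets all of whose pieces are chosen.
Its edges have size at most $a$.
We weight them by $t$, and then add $\max\{0, 1 - \lambda(Q)\}$
to the weight of the one-vertex edge at each chosen piece $Q$.
Now every vertex lies in edges of total weight at least $1$.
Two pieces in the same bin lie in no common edge.
By~\eqref{eSpread}, two pieces in different bins lie together
in edges of total weight at most $mp\,\sigma^{-a} \leq \gamma$.

By~\eqref{eY} and Claim~\ref{cDeficit}, for some outcome
the total weight is at most $\rho w + (a + 7)\eta n$.
The chosen pieces partition $V(G)$,
so a cover of the hypergraph yields a cover of $V(G)$ by independent sets.
By Theorem~\ref{tKahn},
\[
\chi(G) \leq (1 + \eta)\bigl(\rho w + (a + 7)\eta n\bigr)
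\leq \rho w + (2a + 17)\eta n = \rho w + \eps n. \qedhere
\]
\end{proof}

\section{Proving the main results}
\label{sProving}
We start with the partition theorem.

\begin{proof}[Proof of Theorem~\ref{mainDivide}]
Every clique lies in a window,
so the $(k,\eps)$-division given by Proposition~\ref{pDivide} has the required property.
\end{proof}

For Theorem~\ref{mainTransfer}, we use the shifting technique of Hochbaum and Maass~\cite{HM},
with a different shift for each part of the partition.

\begin{proof}[Proof of Theorem~\ref{mainTransfer}]
We write $\rho = \rho(G)$ and $w = \omega(G)$.
Let $k = \lceil 30/\eps \rceil$ and $a = 4k^2$,
and let $n_0$ be given by Proposition~\ref{pRound} for $a$ and $1/(ak)$.
For large $w$, Theorem~\ref{mainDivide} gives a partition $V_1, \dots, V_k$ of $V(G)$
with $\omega(V_j) \leq (1 + 1/k)\,w/k$ for every $j$.

Let $Z_j$ consist of the vertices $(x,y)$ of $V_j$ such that
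$\lfloor x \rfloor$ or $\lfloor y \rfloor$ is congruent to $j$ modulo $k$,
and let $Z = Z_1 \cup \dots \cup Z_k$.
On a clique, each of $\lfloor x \rfloor$ and $\lfloor y \rfloor$ takes at most two values,
so a clique meets at most four of the sets $Z_j$.
Hence $\omega(Z) \leq 8w/k$,
and the bound $\chi \leq 3\omega$ from~\cite{KKN} gives $\chi(G[Z]) \leq 24w/k$.

Every component $H$ of $G[V_j \sm Z_j]$ lies in a square of side $k$,
and so it is covered by $a$ cliques.
Thus $H$ has independence number at most $a$ and at most $a\,\omega(V_j)$ vertices.
Also, $\rho(H) \leq \rho$.
By Proposition~\ref{pRound}, or trivially if $H$ has fewer than $n_0$ vertices,
we get $\chi(H) \leq (\rho + 1/k)\,\omega(V_j) + n_0$.
We use disjoint sets of colours for $Z$ and for the $k$ sets $V_j \sm Z_j$.
Since $\rho \leq 3$, we obtain
\[
\chi(G) \leq \left(\rho + \frac{1}{k}\right)\left(1 + \frac{1}{k}\right) w + k n_0 + \frac{24w}{k}
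\leq \rho w + \frac{29w}{k} + k n_0.
\]
For $w \geq k^2 n_0$, this is at most $(\rho + \eps)w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainBounds}]
Let $\eps > 0$, and let $w_0$ be given by Theorem~\ref{mainTransfer}.
Every $C$-graph $G$ satisfies $\rho(G) \leq \rho(C)$,
and those with clique number less than $w_0$ need at most $3w_0$ colours.
Hence $f_C(w) \leq \max\{3w_0,\ (\rho(C) + \eps)w\}$, where $w_0$ does not depend on $C$.

Conversely, fix a $C$-graph $G$ and repeat each of its translates
$t = \lfloor w/\omega(G) \rfloor$ times.
The resulting $C$-graph has clique number at most $w$ and chromatic number at least $t\chi_f(G)$.
Thus $\liminf_{w \to \infty} f_C(w)/w \geq \chi_f(G)/\omega(G)$.
Taking the supremum over $G$ proves item~(1).
Items (2) and (3) follow from Proposition~\ref{pFrac} and the upper bound on $f_C(w)$ above.
\end{proof}

\end{document}
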